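# An exact formula for the number of convex polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit formula for the number of combinatorial types of convex polyhedra with $i$ vertices and $j$ faces, a polyhedron and its mirror image being of the same type. This answers a question that goes back to Steiner (1832). The formula is a sum over the possible symmetries, in which the orientation-preserving terms were known. We determine the others, which come from (1) the antipodal map, (2) rotary reflections, and (3) reflections. Each is expressed through algebraic series and their logarithms. As a consequence, unlabelled planar graphs can be counted exactly in polynomial time.

*2020 Mathematics Subject Classification.* Primary 05A15; Secondary 05C30, 52B05.

## 1. Introduction

Two convex polyhedra have the same *combinatorial type* if some bijection between their vertices, edges and faces preserves incidences. There is one type with four faces, there are two with five faces, and seven with six. Steiner [18] asked for the general rule:

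> *How many types of convex polyhedra have a given number of faces?*

By the theorems of Steinitz and Whitney, the types are the unlabelled 3-connected planar graphs. Tutte [21], and Mullin and Schellenberg [16], counted them when a root destroys their symmetries. Walsh [24] and Fusy [11] removed the root, but had to count a chiral polyhedron and its mirror image separately. Bender and Wormald [4] showed that symmetries are asymptotically negligible. For Steiner's numbers themselves we know of no earlier formula, and the standard tables come from exhaustive generation [8, 10]. What is missing is the enumeration of polyhedra with an orientation-reversing symmetry.

Our starting point is the way in which Bousquet-Mélou and Krattenthaler [6, Sec. 4] count symmetric trees, and then symmetric tree-rooted maps. A symmetry preserves the centre of the tree, which is a node or an edge. Cutting out one sector around the centre leaves a smaller object with a mark, and such objects are easy to count.

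Every planar map is a tree-like assembly of polyhedra and of elementary pieces. Centres therefore reduce the count of symmetric polyhedra to that of symmetric *arbitrary* maps, whose sectors obey no connectivity condition. For rotations this reduction is due to Fusy. We carry it out for all symmetries, and we solve the sector problem for reflections, where the mirror can meet any number of vertices, edges and faces.

**Results and plan.** Section 2 collects the known counting formulae that we use. Section 3 describes the symmetries, and Section 4 the decomposition. Sections 5–7 treat the three families of symmetries, in Theorems 5, 7 and 9; the last two are new. In each section the theorem is first reduced to a count of arbitrary maps, which is postponed to the lemmas after it. The answer to Steiner's question is Theorem 12 in Section 8. Section 9 compares it with earlier work, and Section 10 applies it to unlabelled planar graphs.

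## 2. Map enumeration

A *map* is a connected graph, with loops and multiple edges allowed, embedded in a closed surface so that all faces are discs. It has at least one edge unless we say otherwise. It is *planar* if the surface is the sphere. A *polyhedron* is a planar map whose graph is simple and 3-connected.

The *flags* of a map are the triangles of its barycentric subdivision. There are four per edge and two per corner. Isomorphisms are the bijections of flags induced by homeomorphisms, which may reverse orientation. An automorphism fixing a flag is trivial. A *rooted* map has a distinguished flag.

Define power series $p,q,s,R,S$ in $u,v$, with $p$ and $q$ vanishing at the origin, by
$$u=p(p+s),\quad v=q(q+s),\quad s=1-2p-2q,\quad R=p/s,\quad S=q/s. \tag{2.1}$$
Thus $1/s=1+2R+2S$. Give weight $u$ to vertices and $v$ to faces. Rooted planar maps, including the map without edges, have generating function $m_1=pqs$; see [1]. We put
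$$G=\frac{m_1}{uv}=\frac1{s(1+R)(1+S)}. \tag{2.2}$$
Rooted maps on the projective plane have generating function [2, 3]
$$\tilde m=\tfrac12\big(s-\sqrt{s^2-4pq}\big)=sRSC,\qquad\text{where } C=1+RSC^2. \tag{2.3}$$

Polyhedra will be counted in the variables
$$x=\zeta u=\frac{R(1-RS)}{1+S},\qquad y=\zeta v=\frac{S(1-RS)}{1+R},\qquad \zeta=\frac{1-RS}{s^2(1+R)(1+S)}. \tag{2.4}$$
These equations define $R=x+\cdots$ and $S=y+\cdots$ as algebraic series in $x,y$. Let $r(i,j)$ be the number of rooted polyhedra with $i$ vertices and $j$ faces. In our parameters, the formula of [16] reads
$$\sum_{i,j} r(i,j)x^iy^j=x^2y^2\Big(n_0-\frac1{(1+R)(1+S)(1-RS)}\Big),\qquad n_0=\frac1{1+x}+\frac1{1+y}-1. \tag{2.5}$$

Variables used as subscripts denote partial derivatives. Let $\mathcal E=u\partial_u+v\partial_v$ and $\Upsilon=(1+2R+2S)/(1-4RS)$. Differentiation of (2.1) gives
$$p_u=q_v=\Upsilon,\quad q_u=2S\Upsilon,\quad (m_1)_u=q,\quad \mathcal ER=\Upsilon R(1+R)(1+2S). \tag{2.6}$$
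Here and below, each identity has a *dual*, obtained by exchanging vertices and faces.

## 3. Symmetries and quotients

The *mass* of a class of weighted objects is the sum of $\operatorname{weight}/|\operatorname{Aut}|$ over its isomorphism classes. By the orbit–stabiliser theorem, marking an object in one of $d$ possible ways multiplies its contribution by $d$.

Every periodic homeomorphism of the sphere is conjugate to an isometry [9]. Hence a non-trivial automorphism $\sigma$ of a planar map generates a group of one of the following *types*.

| type | a generator | order | quotient of the sphere |
|---|---|---|---|
| $kk$, $k\ge2$ | rotation by $2\pi/k$ | $k$ | sphere with two cone points |
| $k\times$, $k\ge1$ | rotation by $\pi/k$, then reflection in the equator | $2k$ | projective plane, with one cone point if $k\ge2$ |
| $k*$, $k$ odd | rotation by $2\pi/k$, then reflection in the equator | $2k$ | disc, with one cone point if $k\ge3$ |

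In the quotient map, a cone point is a vertex or the centre of a face. If $k=2$, it may also be the free end of a half-edge, which we call a *bud*.

Along the boundary of the disc we meet a cyclic sequence of vertices and faces. Two consecutive vertices are joined by a *boundary edge*. Two consecutive faces are separated by a *crossing edge*. A vertex and a face meet in a *bisected corner*, so the number of bisected corners is even.

Vertices, edges, faces and corners with trivial stabiliser are *ordinary*. We use two sets of weights on quotients. Everything not listed has weight 1.

| | ordinary vertex, face | cone point at a vertex, face, bud | boundary edge, crossing edge | bisected corner |
|---|---|---|---|---|
| arbitrary maps | $u,\ v$ | $\mu,\ \nu,\ \varepsilon$ | $\alpha,\ \beta$ | $\gamma$ |
| polyhedra | $x,\ y$ | $\mu,\ \nu,\ z$ | $a,\ b$ | $\sqrt w$ |

**Lemma 1.** *Fix a type of order $n$ and a class of planar maps. The mass of the pairs $(\mathfrak m,\sigma)$ of this type, weighted by their quotients, is $\varphi(n)/n$ times the mass of the quotients. Here $\varphi$ is Euler's function.*

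*Proof.* A group $\Gamma$ of the given type has $\varphi(n)$ generators. The sphere is the universal cover of the quotient orbifold. So the quotient determines $(\mathfrak m,\Gamma)$, and each of its automorphisms has $n$ lifts. These lifts are exactly the automorphisms of $\mathfrak m$ that normalise $\Gamma$. ∎

From now on, we orient quotients of type $kk$ and order their cone points, which multiplies masses by 4. We also orient quotients of type $k*$, which multiplies masses by 2. With these conventions, let
$$\operatorname{Rot}_k(x,y;\mu,\nu,z),\qquad \operatorname{Tw}_k(x,y;\mu,\nu,z),\qquad \operatorname{Mir}_k(x,y;\mu,\nu;a,b,w)$$
be the masses of the quotients of polyhedra of types $kk$, $k\times$ and $k*$.

## 4. Centres of maps

**Lemma 2.** *For any automorphism of a finite tree, the number of fixed nodes, minus the number of edges with both ends fixed, plus the number of reversed edges, equals $1$.*

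*Proof.* The centre of the tree is invariant. If it is a reversed edge, nothing else is invariant. Otherwise the fixed nodes form a non-empty subtree, and no edge is reversed. ∎

We apply this to two classical decompositions; compare [11, 22].

The *blocks* of a planar map are its maximal non-separable submaps, including loops and bridges. The map is recovered from any block by inserting a rooted map, possibly without edges, in each corner. Such *insertions* have generating function $G$.

A *hinge* is a pair formed by a vertex and an incident face. If they share $m$ corners, then $m$ arcs drawn from the centre of the face through these corners cut the map into a cyclic sequence of $m$ rooted maps. These are *primitive*: they have an edge, and their root vertex and root face share only the root corner. An insertion is a sequence of primitive maps, so the latter have generating function $1-1/G$.

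Each corner of a block determines a hinge, to which we join the block. The result is a tree. Indeed, inserting a new block in a corner joins it to one old hinge, and otherwise only to new hinges.

By Tutte's decomposition, a block with at least two edges is in turn described by a unique tree. Its leaves are the edges of the block. Its inner nodes, the *bricks*, are polyhedra, polygons and bonds (duals of polygons), the last two with at least three edges. No two polygons and no two bonds are adjacent. We call the edges of this tree *splits*, and view each split as a digon. A *core* is a brick or a split.

**Proposition 3.** *For every automorphism of a planar map, the numbers of invariant objects satisfy*
$$1=\#\text{hinges}-\#\text{corners of blocks}+\#\text{edges}+\#\text{bricks}-\#\text{straight splits}+\#\text{reversed splits}. \tag{4.1}$$
*An invariant split is called reversed if its two sides are exchanged, and straight otherwise.*

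*Proof.* Apply Lemma 2 to the tree of blocks and hinges, in which no edge can be reversed. Then apply it to the tree of each invariant block. A block with one edge is counted by that edge. ∎

To form a *network*, take a rooted non-separable planar map with at least two edges, make insertions in all corners except the four next to the root edge, and delete the root edge. The two ends and the two faces of that edge carry no weight. The network is *series* or *parallel* if the root edge was attached to a polygon or a bond, respectively.

A map with a marked core is obtained from the core, in a unique way, by putting a network on each edge and an insertion in each corner. There are three restrictions. A polygon receives no series network, a bond receives no parallel network, and the two networks of a split are neither both series nor both parallel.

Let $N$ be the generating function of networks. The root edge of a map is a bridge, a loop, or neither, so
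$$m_1-uv=uv(u+v)G^2+u^2v^2G^4N. \tag{4.2}$$
With (2.1) and (2.2), this gives $G^2N=\zeta$.

We also need symmetric networks, weighted by their quotients. Let $Z$, $A$ and $B$ count those invariant under the half-turn, the reflection fixing the ends, and the reflection exchanging the ends. Let $c$ count the symmetric insertions in a bisected corner, the empty one having weight $\gamma$. Set
$$z=GZ/\zeta,\qquad a=GA,\qquad b=GB,\qquad w=\zeta c^2/G. \tag{4.3}$$
The subscripts s and p indicate the parts that come from series and parallel networks.

**Proposition 4.** *Fix a type and a quotient of a core. The quotients of maps with such a marked invariant core have mass $\zeta^{-\chi}$ times the mass of the core quotient, taken with the weights for polyhedra. Here $\chi=1$ for the types $1\times$ and $1*$, and $\chi=0$ otherwise. The three restrictions are imposed by means of*
$$\frac{N_{\rm s}}N=\frac{x}{1+x},\quad z_{\rm s}=\frac{\mu+xz}{1+x},\quad a_{\rm s}=\frac{a^2}{1+a},\quad b_{\rm s}=\frac{w+xb}{1+x},$$
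$$\frac{N_{\rm p}}N=\frac{y}{1+y},\quad z_{\rm p}=\frac{\nu+yz}{1+y},\quad b_{\rm p}=\frac{b^2}{1+b},\quad a_{\rm p}=\frac{w+ya}{1+y}.$$

For instance, an ordinary edge of a bond contributes a factor $1/(1+y)$. The two networks of a reversed split are isomorphic, so it contributes a factor $1-N_{\rm s}/N-N_{\rm p}/N=n_0$.

*Proof.* A flag of the core determines a flag of the map. Thus the group acts faithfully on the core, which can be drawn invariantly. We must choose one network for each orbit of edges and one insertion for each orbit of corners, invariant under the respective stabiliser.

Suppose that the quotient of the core has $i$, $j$, $e$, $f$ ordinary vertices, faces, edges and corners. Suppose that it has $e_z$ buds, $e_a$ boundary edges, $e_b$ crossing edges and $2h$ bisected corners. Euler's relation and a count of flags give
$$e=i+j+h-e_z-\chi,\qquad f=2e+e_z+e_a+e_b-h.$$
Therefore
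$$u^iv^jN^eG^fZ^{e_z}A^{e_a}B^{e_b}c^{2h}=\zeta^{-\chi}x^iy^jz^{e_z}a^{e_a}b^{e_b}w^h.$$

From a series network, remove the first non-series factor, and also the last one if the symmetry exchanges the ends. This gives
$$N_{\rm s}=(N-N_{\rm s})uG^2N,\qquad A_{\rm s}=(A-A_{\rm s})GA,$$
$$Z_{\rm s}=(N-N_{\rm s})(\mu G+uG^2Z),\qquad B_{\rm s}=(N-N_{\rm s})(c^2+uG^2B).$$
The first row of formulae follows. The second is its dual. ∎

In each of the next three sections, we sum (4.1) over all quotients of a given type and solve for the contribution of the polyhedra.

## 5. Polyhedra with a rotation

Write
$$\delta=\frac{(1-RS)z-(1+S)\mu-(1+R)\nu}{(1+R)(1+S)}.$$

**Theorem 5** (cf. Fusy [11]). *For $k\ge3$,*
$$\operatorname{Rot}_k=\mu^2\log\frac{1+R+S}{(1+R)(1+y)}+2\mu\nu\log\frac{(1+R)(1+S)}{1+R+S}+\nu^2\log\frac{1+R+S}{(1+S)(1+x)}.$$
*Moreover,*
$$\operatorname{Rot}_2=\operatorname{Rot}_3+y\mu^2+x\nu^2+xyz^2-\frac{y(\mu+xz)^2}{1+x}-\frac{x(\nu+yz)^2}{1+y}-RS\delta^2.$$

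*Example.* The first term of $\operatorname{Rot}_3$ is $2\mu\nu xy$. It represents the pyramid, with the two orders of its cone points.

*Proof of Theorem 5.* Let $F(u,v)$ be the mass of oriented planar maps. For $k\ge3$, a quotient is an arbitrary planar map with two marked vertices or faces. The total mass is
$$\mu^2F_{uu}+2\mu\nu F_{uv}+\nu^2F_{vv}. \tag{5.1}$$
No corner, edge or split is invariant. An invariant hinge gives a cycle of primitive maps, hence the term $2\mu\nu\log G$. An invariant bond has the axis through its vertices, and gives
$$\mu^2\sum_{m\ge1}\frac1m\Big(\frac y{1+y}\Big)^m=\mu^2\log(1+y).$$
Polygons give the dual term. The first formula now follows from Lemma 6 below.

Let $k=2$. A quotient with one bud is a rooted map, possibly without edges, with a marked vertex or face. A second bud can be placed in $2e+1$ ways if there are $e$ edges. By (2.6) we have $(2\mathcal E-3)m_1=pq$. So the quotients whose first cone point is a bud have mass $\varepsilon(q\mu+p\nu+pq\varepsilon)$.

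The edge above that bud is a loop, a bridge, or neither, whence
$$q\mu+p\nu+pq\varepsilon=vG\mu+uG\nu+uvG^2Z.$$
This simplifies to
$$s\varepsilon=\delta, \tag{5.2}$$
so $z$ may replace $\varepsilon$ as an independent variable.

The total mass is (5.1) plus $2\varepsilon(q\mu+p\nu)+pq\varepsilon^2$. No corner is invariant, and the other terms of (4.1) are as follows.

| invariant object | mass |
|---|---|
| hinge | $2\mu\nu\log G$ |
| edge | $2\varepsilon(q\mu+p\nu)+2pq\varepsilon^2$ |
| bond, axis through its vertices | $\mu^2\big(\log(1+y)-\frac y{1+y}\big)$ |
| bond, other axis | $xz_{\rm p}^2-\frac{x\nu^2}{1+y}$ |
| polygon | the duals of the previous two rows |
| straight split | $xy(z^2-z_{\rm s}^2-z_{\rm p}^2)$ |
| reversed split | $(y\mu^2+x\nu^2)n_0$ |

In the fourth row, the quotient has one vertex and $m\ge1$ nested loops, with $m-1$ faces between them. Each of the two remaining faces contains a cone point, with total weight $\nu+y(z-z_{\rm p})=z_{\rm p}$. We use
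$$\sum_{m\ge1}\frac{y^{m-1}}{(1+y)^m}=1. \tag{5.3}$$
In both rows for bonds, the digon has been subtracted. Substituting the table in (4.1) gives the second formula. ∎

**Lemma 6.** *We have*
$$F_{uu}=\log\frac{1+R+S}{1+R},\qquad F_{uv}=\log\frac{1+2R+2S}{1+R+S}.$$

*Proof.* Rooting gives $2(\mathcal E-2)F=m_1-uv$. By (2.6), it follows that $\mathcal EF_{uu}=S\Upsilon$ and $\mathcal EF_{uv}=(\Upsilon-1)/2$. Also by (2.6),
$$\mathcal E(R+S)=\Upsilon(1+R+S)(R+S+2RS).$$
Hence the right-hand sides have the same images under $\mathcal E$ as the left-hand sides. All four series vanish at the origin. ∎

## 6. Polyhedra with a projective quotient

Write
$$T=\frac14\log\frac{(1+R)(1+SC)^2}{(1+R+S)(1+y)},\qquad T'=\frac14\log\frac{(1+S)(1+RC)^2}{(1+R+S)(1+x)}.$$

**Theorem 7.** *For $k\ge3$ we have $\operatorname{Tw}_k=\mu T+\nu T'$. Moreover,*
$$\operatorname{Tw}_2=\mu T+\nu T'+\tfrac12RSC\,\delta,$$
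$$\operatorname{Tw}_1=xT+yT'+\frac{xy}4-\frac{RSC(1-RS)(1+2R+2S)}{4(1+R)(1+S)}.$$

*Example.* At $y=x$ we find $\operatorname{Tw}_1=x^7/12+\cdots$. The quotients of the cube and of the octahedron by the antipodal map each contribute $1/24$.

*Proof of Theorem 7.* The automorphism has no fixed point on the sphere, so no hinge, corner or edge is invariant. All automorphisms of a digon have order at most 2, so splits occur only for $k=1$. In that case they are reversed.

A bond admits a group of type $k\times$ exactly when it has $2km$ edges for some $m$, and this group is then unique. The bond has $8km$ automorphisms, so its quotient has $4m$.

Let $\tilde F(u,v)$ be the mass of maps on the projective plane. For $k\ge3$ the total mass is $\mu\tilde F_u+\nu\tilde F_v$. Bonds contribute
$$\mu\sum_{m\ge1}\frac1{4m}\Big(\frac y{1+y}\Big)^m=\frac\mu4\log(1+y),$$
and polygons contribute the dual. Lemma 8 below gives the first formula.

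For $k=2$, the cone point may also be a bud in any corner. This adds $\varepsilon\tilde m/2$ to the total mass, which equals $RSC\delta/2$ by (2.3) and (5.2).

For $k=1$, rooting gives $4(\mathcal E-1)\tilde F=\tilde m$, so that
$$\zeta\tilde F=x\tilde F_u+y\tilde F_v-\zeta\tilde m/4.$$
On the other hand, (4.1) and Proposition 4 give
$$\zeta\tilde F=\operatorname{Tw}_1+\frac x4\Big(\log(1+y)-\frac y{1+y}\Big)+\frac y4\Big(\log(1+x)-\frac x{1+x}\Big)+\frac{xy\,n_0}4.$$
Comparing the two expressions gives the last formula. ∎

**Lemma 8.** *We have $4\tilde F_u=2\log(1+SC)-F_{uu}$.*

*Proof.* Put $d=1-2RSC$. Differentiating $\tilde m^2-s\tilde m+pq=0$ gives
$$4\mathcal E\tilde F_u=\tilde m_u=\Upsilon\big(S+2RS+2RSC(1+2S)\big)/d.$$
Applying $\mathcal E$ to $SC=S+R(SC)^2$ gives
$$d\,\mathcal E(SC)=\mathcal ES+(SC)^2\mathcal ER=\Upsilon(1+SC)\big(S+RS+RSC(1+S)\big).$$
Together with $\mathcal EF_{uu}=S\Upsilon$, this shows that the two sides of the claim have the same image under $\mathcal E$. Both vanish at the origin. ∎

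## 7. Polyhedra with a mirror

Let $\xi,\eta,J$ be the power series in $x,y,a,b,w$ without constant term that satisfy
$$\begin{aligned}
\xi\big(R+(1-J)(1-\eta)\big)&=\frac{R(1+b)}{1+S},\\
\eta\big(S+(1-J)(1-\xi)\big)&=\frac{S(1+a)}{1+R},\\
J+\xi\eta(1-J)&=R\eta\,\frac{1-\xi}{1-\eta}+S\xi\,\frac{1-\eta}{1-\xi}+\frac{w\,\xi\eta}{(1-RS)(1-\xi)(1-\eta)}.
\end{aligned}\tag{7.1}$$
They exist and are unique, since the Jacobian matrix at the origin is the identity. Both $\xi/R$ and $\eta/S$ are power series with constant term 1. Put
$$U=\log\frac{(1+R)\xi}{(1+b)R},\qquad V=\log\frac{(1+S)\eta}{(1+a)S},$$
$$\Theta=1+2R+2S-\frac{w+x(1+b)+y(1+a)}{1-RS}-\xi\eta(1-J).$$

**Theorem 9.** *For odd $k\ge3$ we have $\operatorname{Mir}_k=\mu U+\nu V$. Moreover,*
$$\begin{aligned}\operatorname{Mir}_1={}&x(U+b)+y(V+a)+w+\frac{w^2}2-\frac{(w+xb)^2}{2(1+x)}-\frac{(w+ya)^2}{2(1+y)}\\&+(1-RS)\Big(\frac{1+\Theta^2-(R+S+J)^2}{2(1+R)(1+S)}-1\Big).\end{aligned}$$

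*Example.* The first term of $U$ is $ya$, which represents the bipyramid. At $x=y=w=t^2$ and $a=b=t$ we find
$$\operatorname{Mir}_1=t^8+2t^{10}+\tfrac83t^{11}+2t^{12}+8t^{13}+\tfrac{31}2t^{14}+\cdots.$$

*Proof of Theorem 9.* Call a quotient of type $1*$ a *half-map*. Let $\Phi(u,v,\alpha,\beta,\gamma)$ be the mass of half-maps, plus $\gamma^2$. At half of the bisected corners the boundary passes from a vertex to a face. Rooting at such a corner shows that $c=\Phi_\gamma/2$.

Put $H=\Phi_\alpha-c^2$ and $K=\Phi_\beta-c^2$. A boundary edge is a bridge, a loop, or neither, so $\Phi_\alpha=c^2+vG+vG^2A$. With its dual and (4.3), this yields
$$H=\frac{sS(1+a)}{1+R},\qquad K=\frac{sR(1+b)}{1+S},\qquad c^2=\frac{sw}{1-RS}. \tag{7.2}$$
To first order in $u,v,\alpha,\beta,\gamma^2$, we have $(x,y,a,b,w)=(u,v,\alpha+\gamma^2,\beta+\gamma^2,\gamma^2)$. So this change of variables is invertible.

For $k\ge3$ the automorphism has no fixed point and has order greater than 2, so only bricks contribute to (4.1). The total mass is $\mu\Phi_u+\nu\Phi_v$. All edges of an invariant bond cross the mirror, so bonds contribute
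$$\mu\sum_{m\ge1}\frac{(b-b_{\rm p})^m}m=\mu\log(1+b).$$
Polygons contribute the dual. The first formula follows from Lemma 11 below.

Let $k=1$. Let $c_1$ count the symmetric insertions that are primitive. A symmetric insertion is a palindromic sequence of primitive maps, so $c=G(\gamma+c_1)$.

An invariant hinge divides the mirror into two arcs. Each arc is a bisected corner or runs through a symmetric primitive map, and between the two lies an arbitrary sequence of primitive maps. Hence hinges contribute
$$G(\gamma+c_1)^2-\gamma^2=c^2/G-\gamma^2,$$
where the subtraction removes the map without edges.

An invariant corner of a block separates a primitive map from an arbitrary insertion, and the boundary can traverse it in two directions. These corners contribute $2c_1c=2c^2/G-\gamma\Phi_\gamma$. Invariant edges contribute $\alpha\Phi_\alpha+\beta\Phi_\beta$. The remaining terms, multiplied by $\zeta$, are $\operatorname{Mir}_1$ and the following.

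| invariant object | mass times $\zeta$ |
|---|---|
| polygon lying in the mirror | $y\sum_{m\ge3}(a-a_{\rm s})^m/m$ |
| bond with both vertices on the mirror | $\frac12a_{\rm p}^2-\frac{w^2}{2(1+y)}$ |
| straight split lying in the mirror | $\frac y2(a^2-a_{\rm s}^2-a_{\rm p}^2)$ |
| other bonds, polygons and straight splits | the duals of the previous three rows |
| reversed split | $\frac12w^2n_0$ |

In the second row, the half-map has $m\ge1$ parallel ordinary edges. On each side it ends in a face on the mirror, or in an ordinary face and a boundary edge, with total weight $w+y(a-a_{\rm p})=a_{\rm p}$. We apply (5.3) and subtract the digon.

The first three rows, taken with the signs $-,-,+$, add up to
$$y\big(a-\log(1+a)\big)-\frac{(w+ya)^2}{2(1+y)}+\frac{w^2}{2(1+y)}.$$
The total mass is $\Phi-\gamma^2$. Writing
$$\Lambda=\Phi-\alpha\Phi_\alpha-\beta\Phi_\beta-\gamma\Phi_\gamma,$$
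we therefore obtain from (4.1)
$$\begin{aligned}\operatorname{Mir}_1={}&\zeta\Lambda+w+\frac{w^2}2+x\big(b-\log(1+b)\big)+y\big(a-\log(1+a)\big)\\&-\frac{(w+xb)^2}{2(1+x)}-\frac{(w+ya)^2}{2(1+y)}.\end{aligned}$$
Lemma 11 completes the proof. ∎

The next lemma gives polynomial equations for the derivatives of $\Phi$, and the one after it solves them. Note that $g=\gamma/c$ is a power series with constant term 1.

**Lemma 10.** *There is a power series $\ell$ such that*
$$\alpha+\beta+g+c^2+H+K+\ell=1, \tag{7.3}$$
$$(\alpha+g)(\ell+K)=u+g\ell,\qquad(\beta+g)(\ell+H)=v+g\ell, \tag{7.4}$$
$$\ell(\alpha+g)(\beta+g)+g(\ell+H)(\ell+K)=m_1+g\ell. \tag{7.5}$$

*Proof.* Colour the vertices of a map black. Put a white vertex in each face, join it to a black vertex through each corner, and erase the old edges. This is the classical bijection between planar maps and bicoloured quadrangulations.

A half-map becomes a dissection of a disc bounded by a simple cycle. Its boundary edges have weight $\alpha$ if both ends are black, $\beta$ if both are white, and $\gamma$ if they are *mixed*. Each edge of the first two kinds is the base of a triangle. All other edges are mixed, and all other faces are quadrangles. Doubling the disc shows that every such dissection arises.

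A *cactus* is a plane map that obeys the same rules, but whose outer contour need not be simple. Give weight $u$ or $v$ to all its vertices, and weights $\alpha,\beta,\gamma$ to the steps of the contour. Give weight $1/\rho_\bullet$ or $1/\rho_\circ$ to each outer corner, according to its colour. Define
$$X_\bullet=\frac1{\rho_\bullet}\big(u+\text{the generating function of cacti rooted at a black outer corner}\big),$$
and define $X_\circ$ dually. We work with series in $\alpha,\beta,\gamma$ over $\mathbb Q[[u,v]][1/u,1/v]$. Since $X_\bullet=u/\rho_\bullet+O(\alpha,\beta,\gamma)$, we can choose $\rho_\bullet,\rho_\circ$ so that $X_\bullet=X_\circ=1$. We now count cacti in two ways.

*First count.* Cut a cactus at the repeated vertices of its contour. The pieces are half-maps and single mixed edges, and together they have mass $\Phi$. A cactus rooted at a step consists of the piece containing that step, with a rooted cactus or nothing attached at each boundary vertex. Each such vertex contributes $X_\bullet$ or $X_\circ$, that is, 1.

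Thus cacti rooted at a black–black step have generating function $\alpha\Phi_\alpha$, and those rooted at a step from black to white have generating function $\gamma c$. Every black outer corner is followed by one of these steps, so
$$\rho_\bullet=u+\alpha(c^2+H)+gc^2. \tag{7.6}$$

*Second count.* Delete the edges that are not mixed. What remains is an arbitrary bicoloured quadrangulation with a boundary, whose contour is divided into segments of length one or two. This operation is reversible.

Let $m_n$ count such quadrangulations with contour length $2n$, rooted at a black outer corner. For $n=1$ this agrees with Section 2. Put $m_0^\bullet=u$, $m_0^\circ=v$, and $m_n^\bullet=m_n^\circ=m_n$ for $n\ge1$. Deleting the root edge gives Tutte's equation
$$m_n=m_{n+1}+\sum_{i+j=n-1}m_i^\bullet m_j^\circ\qquad(n\ge1). \tag{7.7}$$

Let $\lambda$ mark half the length. The transfer matrix for sequences of segments has determinant
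$$P(\lambda)=\det\begin{pmatrix}\rho_\bullet-\alpha\lambda&-\gamma\sqrt\lambda\\-\gamma\sqrt\lambda&\rho_\circ-\beta\lambda\end{pmatrix}=\rho_\bullet\rho_\circ-P_1\lambda+\alpha\beta\lambda^2,$$
where $P_1=\alpha\rho_\circ+\beta\rho_\bullet+\gamma^2$. Let $I_n^\bullet$ result from expanding $\lambda^n/P(\lambda)$ and replacing each $\lambda^i$ by $m_i^\bullet$. Define $I_n^\circ$ likewise, and omit the colour when $n\ge1$. Inverting the matrix gives
$$c=\gamma I_1,\qquad c^2+K=\rho_\bullet I_1-\alpha I_2,\qquad 1=X_\circ=\rho_\bullet I_0^\circ-\alpha I_1, \tag{7.8}$$
and the dual equations.

Put $\kappa=gI_2$ and $\ell=\kappa-c^2-H-K$. By (7.8) we have $I_1=1/g$ and
$$\rho_\bullet=\alpha\kappa+g(c^2+K),\qquad\rho_\circ=\beta\kappa+g(c^2+H). \tag{7.9}$$
Comparison with (7.6) and its dual proves (7.4).

The sum in (7.7) comes from the divided difference $(\lambda^n-\lambda'^n)/(\lambda-\lambda')$. The divided differences of $\lambda/P$ and $\lambda^2/P$ are
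$$\frac{\rho_\bullet\rho_\circ-\alpha\beta\lambda\lambda'}{P(\lambda)P(\lambda')}\qquad\text{and}\qquad\frac{\rho_\bullet\rho_\circ(\lambda+\lambda')-P_1\lambda\lambda'}{P(\lambda)P(\lambda')}.$$
By linearity, (7.7) and (7.8) therefore give
$$I_1=I_2+1+(\alpha+\beta)I_1,\qquad I_2=I_3+(\rho_\bullet+\rho_\circ)I_1-c^2.$$
The first equation, multiplied by $g$, is (7.3). It also shows that $\ell$ is a power series without constant term.

Use the second equation to eliminate $I_3$ from the identity $m_1=\rho_\bullet\rho_\circ I_1-P_1I_2+\alpha\beta I_3$. We get
$$gm_1=P(\kappa)+\alpha\beta\big(\kappa-\kappa^2-\rho_\bullet-\rho_\circ+gc^2\big).$$
By (7.3) and (7.9), we have $P(\kappa)=g^2(HK-c^2\ell)$, and the bracket equals $g\ell$. Hence $m_1=g(HK-c^2\ell)+\alpha\beta\ell$. Adding $g\ell$ times (7.3) gives (7.5). ∎

**Lemma 11.** *We have $\Phi_u=U+\log(1+b)$, $\Phi_v=V+\log(1+a)$, and*
$$\zeta\Lambda=x\Phi_u+y\Phi_v+(1-RS)\Big(\frac{1+\Theta^2-(R+S+J)^2}{2(1+R)(1+S)}-1\Big).$$

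*Proof.* Put $Y=g\ell$ and $Q=g(\ell+H)(\ell+K)$. Multiplying (7.5) by $Q$ and using (7.4), we obtain
$$Y(u+Y)(v+Y)+Q^2=Q(m_1+Y).$$
This cubic curve has a node. Indeed, with $Q'=Q-(s+p+q)Y$, equation (2.1) turns it into
$$Y(pq-Y)^2-sQ'(pq-Y)+Q'^2=0. \tag{7.10}$$

In this proof, a subscript 0 denotes the value at $\alpha=\beta=\gamma=0$. By (7.8), (7.2) and (4.2),
$$g_0=1/G,\qquad Y_0=uv\zeta=pq(1-RS),\qquad Q_0=m_1(1+x)(1+y).$$
In particular $Y\ne pq$, and we may set $\tau=Q'/(pq-Y)$ and $\omega=s-\tau$. Then (7.10) and the definition of $\tau$ give
$$Y=\tau\omega,\qquad Q=\tau(p+\omega)(q+\omega).$$
Both roots of $\tau^2-s\tau+Y=0$ are power series, so $\tau$ is one. Since $(1+x)(1+y)=(1-RS)(1+R+S)+R^2S^2$, we find $\tau_0=sRS$. Thus $\tau$ has no constant term.

Define, for the moment, $J=\tau/s$, and define $\xi,\eta$ by the first two equations below. The other four follow from the previous display, from (7.4), and from $u+\tau\omega=(p+\tau)(p+\omega)$ and its dual:
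$$\begin{aligned}\ell+K&=\xi(p+\omega),&\ell+H&=\eta(q+\omega),&\ell&=\xi\eta\omega,\\ \alpha+g&=\frac{p+\tau}\xi,&\beta+g&=\frac{q+\tau}\eta,&g&=\frac\tau{\xi\eta}.\end{aligned}\tag{7.11}$$
Since $\tau+\omega+2p+2q=1$, equation (7.3) becomes
$$c^2=(1-\xi)(1-\eta)\Big(\frac\tau{\xi\eta}+\omega\Big)-\frac{p(1-\xi)^2}\xi-\frac{q(1-\eta)^2}\eta.$$
Substituting these expressions for $K$, $H$ and $c^2$ in (7.2) gives exactly (7.1). So $\xi,\eta,J$ are the series defined there. Moreover, $\theta=\alpha+\beta+g$ equals $s\Theta$ by (7.3), and
$$\xi_0=\frac R{1+R},\qquad\eta_0=\frac S{1+S},\qquad J_0=RS,\qquad\Theta_0=(1+R)(1+S).$$

It remains to integrate. Taking differentials in all five variables, we have
$$d\Lambda=\Phi_u\,du+\Phi_v\,dv-\Omega,\qquad\Omega=\alpha\,dH+\beta\,dK+\theta\,d(c^2).$$
Using first (7.3) and then (7.11), we compute
$$\begin{aligned}-\Omega&=\theta\,d\theta+(\alpha+g)\,d(\ell+K)+(\beta+g)\,d(\ell+H)-g\,d\ell\\&=u\,d\log\xi+v\,d\log\eta+dE,\end{aligned}$$
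where $E=\frac12\theta^2-\frac12(p+q+\tau)^2-pq$. The form $\Omega$ vanishes at $\alpha=\beta=\gamma=0$. Subtracting this special case gives
$$d\Lambda=\Phi_u\,du+\Phi_v\,dv+u\,d\log\frac\xi{\xi_0}+v\,d\log\frac\eta{\eta_0}+d(E-E_0).$$
Since $\Lambda_0=0$, the components along $d\alpha,d\beta,d\gamma$ show that
$$\Lambda=u\log(\xi/\xi_0)+v\log(\eta/\eta_0)+E-E_0.$$
The components along $du$ and $dv$ then give $\Phi_u=\log(\xi/\xi_0)$ and $\Phi_v=\log(\eta/\eta_0)$. Finally,
$$E-E_0=\tfrac12s^2\big(1+\Theta^2-(R+S+J)^2-2\Theta_0\big),$$
and multiplication by $\zeta$ finishes the proof. ∎

## 8. Polyhedra with prescribed numbers of vertices and faces

**Theorem 12.** *Let $\mathsf p(i,j)$ be the number of combinatorial types of convex polyhedra with $i$ vertices and $j$ faces. Then*
$$\begin{aligned}\sum_{i,j}\mathsf p(i,j)x^iy^j={}&\sum_{i,j\ge4}\frac{r(i,j)}{4(i+j-2)}x^iy^j+\sum_{k\ge2}\frac{\varphi(k)}{4k}\operatorname{Rot}_k(x^k,y^k;x,y,1)\\&+\sum_{k\ge1}\frac{\varphi(2k)}{2k}\operatorname{Tw}_k(x^{2k},y^{2k};x^2,y^2,1)\\&+\sum_{k\text{ odd}}\frac{\varphi(k)}{4k}\operatorname{Mir}_k(x^{2k},y^{2k};x^2,y^2;x^k,y^k,x^ky^k),\end{aligned}$$
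*where the terms on the right are given by (2.5) and Theorems 5, 7 and 9.*

The number asked for by Steiner is the finite sum of $\mathsf p(i,j)$ over $4\le i\le2j-4$.

*Example.* Setting $x=y$ counts polyhedra by their number $i+j-2$ of edges. The four sums contribute as follows, and the totals agree with the tables in [10].

| edges | 6 | 8 | 9 | 10 | 11 | 12 |
|---|---|---|---|---|---|---|
| identity | 1/24 | 1/8 | 1/6 | 3/5 | 3/2 | 107/24 |
| types $kk$ | 11/24 | 3/8 | 5/6 | 9/10 | 1/2 | 73/24 |
| types $k\times$ | 1/4 | 0 | 0 | 0 | 0 | 5/8 |
| types $k*$ | 1/4 | 1/2 | 1 | 1/2 | 2 | 31/8 |
| total | 1 | 1 | 2 | 2 | 4 | 12 |

*Proof of Theorem 12.* The number of polyhedra is the mass of the pairs formed by a polyhedron and one of its automorphisms. The identity gives the first sum, since a polyhedron has $4(i+j-2)$ flags. Lemma 1 and the conventions after it give the factors in the other sums.

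An ordinary vertex or face has $k$ lifts in type $kk$, and $2k$ lifts otherwise. A cone point has one lift in type $kk$, and two otherwise. A vertex or face on the boundary has $k$ lifts. Finally, the number of boundary vertices is the number of boundary edges plus half the number of bisected corners, and dually for faces. This gives the stated substitutions. ∎

## 9. Relation to earlier work

### 9.1. Orientation-preserving symmetries

Twice the first line of Theorem 12 counts polyhedra with mirror images distinguished. These numbers were obtained by Walsh [24]. Fusy [11] found explicit series for them from the centres of the two trees of Section 4, described in terms of quadrangulations. Theorem 5 is thus not new, and we proved it in order to have it in our parameters.

The use of quotient maps is due to Liskovets; see [14]. Lemma 2 is a form of Otter's dissimilarity principle [17]. The passage between general and simple boundaries in Lemma 10 is a classical substitution; see for instance [7].

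### 9.2. Orientation-reversing symmetries

Wormald [25] counted arbitrary planar maps up to all homeomorphisms by recurrences, and Liskovets [14] reduced that problem to counts of quotients. Symmetric triangulations were studied by Tutte [23] and by Kang and Sprüssel [13]. Stufler [19] recently found the asymptotic number of unlabelled cubic planar graphs.

We understand that Wormald extended his recursive method to 3-connected maps in unpublished work. We therefore claim no priority for the mere existence of an efficient way to count polyhedra. To our knowledge, the closed forms in Theorems 7, 9 and 12 are new.

## 10. Unlabelled planar graphs

The enumeration of planar graphs was proposed by Harary; see [20]. Liskovets and Walsh [15] laid out a programme for it. Gagarin, Labelle, Leroux and Walsh [12] express 2-connected planar graphs through the *edge index series* $W$ of polyhedra.

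This series is the mass of the pairs formed by a polyhedron and an automorphism $\sigma$, with the following weights. A cycle of $i$ vertices has weight $a_i$. A cycle of $i$ edges has weight $b_i$ if $\sigma^i$ fixes their ends, and $c_i$ otherwise. Our theorems determine $W$, since the type and the weight of a quotient determine all these cycles. The notation in this section is independent of the earlier one.

**Corollary 13.** *The number of unlabelled planar graphs with $n$ vertices can be computed exactly in time polynomial in $n$.*

*Proof.* By iterating (2.4) and (7.1), we can expand the series of Theorems 5, 7 and 9 to order $O(n)$ in polynomial time. This yields the polynomially many terms of $W$ that have at most $n+2$ vertices.

Let $X(t)$ count unlabelled connected planar graphs with a root vertex, and write $f_i=f(t^i)$ for any series $f$. Let $D$ count the two-pole planar networks of [12], with a rooted connected graph attached at each inner vertex. Let $E$ count those that have an automorphism exchanging the poles. Evaluate $W$ and its derivatives at $a_i=X_i$, $b_i=D_i$, $c_i=E_i$. The network equations of [12, Secs. 3–4] specialise to
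$$K=\frac{XD^2}{1+XD}+\frac{2W_{b_1}}{X^2},\qquad K'=Y+\frac{2W_{c_1}}{X_2},\qquad Y=\frac{D_2(X+X_2E)}{1+X_2D_2},$$
$$1+D=2\exp\sum_{i\ge1}\frac{K_i}i,\qquad1+E=2\exp\Big(\sum_{i\text{ odd}}\frac{K'_i}i+\sum_{i\text{ even}}\frac{K_i}i\Big).$$

Their dissymmetry theorem shows that blocks with a rooted connected graph at each vertex are counted by
$$\begin{aligned}B={}&W+\sum_{i\ge1}\frac{\varphi(i)}{2i}\log(1+X_iD_i)-\frac{XD}2+\frac{X^2D^2+(X+X_2E)Y-(X^2+X_2)D_2}4\\&+\frac{X^2}2\big(D-(1+D)K\big)+\frac{X_2}2\big(E-(1+E)K'\big).\end{aligned}$$
Eliminate $K$ and $K'$ by the two exponential equations. Then the equations for $K$ and $K'$ say that $B$ is stationary in $D$ and $E$. Its derivative with respect to $a_1$, which counts blocks with one bare root vertex, is therefore
$$L=W_{a_1}+\frac{X^2D^3}{2(1+XD)}+\frac{Y-XD_2}2+X\big(D-(1+D)K\big).$$
By the block decomposition [5, Sec. 4.2], we have $X=t\exp\sum_iL_i/i$. Connected planar graphs are counted by $Q=X+B-XL$, and all planar graphs by $\exp\sum_iQ_i/i$.

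Suppose that $X$ is known modulo $t^{m+1}$, and $D,E$ modulo $t^m$. Every term of $K$, $K'$ and $L$ contains a factor $X_i$. So the equations give $D,E,L$ modulo $t^{m+1}$, and then $X$ modulo $t^{m+2}$. Starting from $X=t+\cdots$ and $D=E=1+\cdots$, we need at most $n$ rounds. Each uses polynomially many operations on rational numbers of polynomial length. ∎
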